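\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[text={14.5cm,22cm}]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathscr{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ff}{\mathfrak{F}}
\newcommand{\If}{\mathfrak{I}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\uf}{\mathfrak{u}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\pls}{\mathfrak{pls}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\Eis}{\mathrm{R}^{\mathrm{Eis}}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Lie}{Lie}
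\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ari}{ari}
\DeclareMathOperator{\lu}{lu}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}

\title[Relations of depth four between elliptic derivations]
{On the relations of depth four in the derivation Lie algebra of mixed elliptic motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The geometric part $\uf$ of the fundamental Lie algebra of universal mixed
elliptic motives acts on a free Lie algebra of rank two through an explicit Lie
algebra $\E$ of derivations. Pollack attached congruences in $\E$ to modular
forms. Those of cusp forms were lifted to true relations by Baumard and Schneps
in depth $3$, and by Hain and Matsumoto in every depth. We prove that in depth
$4$, in all weights, these relations generate all the others, and that the
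congruences of Eisenstein series never lift. Thus $\uf\to\E$ is injective in
depth $4$. We also show that in this depth $\E$ is cut out by the linearized
double shuffle equations, and we find its dimensions. The proofs use Voronoi
cochains of $\GL_4(\Z)$ with poles. The two theorems on these cochains that we
need are established in the appendices.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

The fundamental Lie algebra of Hain and Matsumoto's category of universal mixed
elliptic motives \cite{HM} has a geometric part $\uf$, with one family of
generators for each Eisenstein series on $\SL_2(\Z)$. It acts on $\Lie[a,b]$
through a Lie algebra $\E$ of derivations, graded by weight and depth. This
action is expected to be faithful, but no presentation of $\E$ is known.

Pollack \cite{P} found all the quadratic relations that hold in $\E$ modulo the
third step of a filtration $\Theta$. In each depth they are indexed by modular
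forms, and he asked which of these congruences lift to relations. Baumard and
Schneps \cite{BS} lifted those of depth $3$. Hain and Matsumoto, using period
computations of Brown, lifted those of cusp forms in every depth, and showed that
the lifts already hold in $\uf$.

Three questions remain. Can the congruence of an Eisenstein series lift? Do the
cuspidal relations generate all the relations of $\E$, which would make the action
of $\uf$ faithful? And is $\E$ the whole of the Lie algebra $\pls$ of polar
solutions to the linearized double shuffle equations, as Brown asks in \cite{B2}?
Up to depth $3$ there is no Eisenstein congruence, and the last two questions have
positive answers by work of Goncharov \cite{G1} and Brown \cite{B2,B3}. Beyond
that, to our knowledge, they have been settled only in the low weights
accessible by computer (see \cite{P,BMS}). We answer all three in depth $4$,
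in every weight. They remain open in depth $5$ and above.

The argument of \cite{BS} rests on the fact that a polynomial solution of depth
$3$ is a combination of brackets of polynomial solutions of depth $1$. This fails
in depth $4$, where exceptional solutions attached to cusp forms appear \cite{B1}.
At the same time the residues of elements of $\E$ begin to satisfy additional
relations, also counted by cusp forms, any of which might come from a new relation
in $\E$. We show that the two phenomena cancel: they are the target and the source
of a connecting homomorphism, which we prove injective by means of Hecke operators
and the non-vanishing of an $L$-value.

The link between double shuffle and the Voronoi complex is due to Goncharov, who
treats rank $4$ in \cite{G2}. The cohomology of $\GL_4(\Z)$ that it calls for was
computed by Horozov \cite{Ho}. Their work concerns polynomial coefficients, which
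here means relations not involving the derivation $\eps_0$. What we add is the
treatment of poles and the study of the connecting homomorphism.

\subsection{The relations of \texorpdfstring{$\E$}{E}: definitions and statement of results}

We work over $\C$. Let $\Der^0$ be the Lie algebra of derivations of $\Lie[a,b]$
that annihilate $[a,b]$. A derivation has \emph{weight} $n$ and \emph{depth} $d$
if it raises the total degree by $n$ and the degree in $b$ by $d$. For even
$k\ge0$, let $\eps_k\in\Der^0$ be the derivation of weight $k$ and depth $1$ with
$\eps_k(a)=\ad(a)^k(b)$. These generate $\E$. The derivation $\eps_2$ is central,
and for $k\ge2$ the elements $\eps_k^{(j)}=\ad(\eps_0)^j(\eps_k)$, $0\le j\le k-2$,
form a basis of an irreducible module for $\mathfrak{sl}_2\subset\Der^0$.

Let $\Ff$ be the free Lie algebra on symbols $e_k^{(j)}$ of weight $k$ and depth
$j+1$, for even $k\ge4$ and $0\le j\le k-2$. We write $e_k=e_k^{(0)}$, and
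$\Ff^{\ge3}$ for the span of the brackets of at least three symbols. The map
\[\pi:\Ff\to\E,\qquad e_k^{(j)}\mapsto\eps_k^{(j)},\]
is $\mathfrak{sl}_2$-equivariant, and $\E=\C\eps_0\oplus\C\eps_2\oplus\pi(\Ff)$.
It factors through a surjection $\Ff\to\uf$, where $\uf$ is taken in its bigraded
form and without the central generator of weight $2$.

Let $\pf^1\supset\pf^2\supset\cdots$ be the descending central series of the
derived algebra $\pf^1$ of $\Lie[a,b]$. We denote by $\Theta^r$ the space of
$D\in\Der^0$ with $D(a),D(b)\in\pf^r$, and by $s_k$ the dimension of the space of
cusp forms of weight $k$ on $\SL_2(\Z)$. The known relations are as follows.

\begin{theo}\label{known}\leavevmode
\begin{enumerate}[i)]
\item \textup{(Pollack \cite[Thm.~2]{P})} Consider the $\mathfrak{sl}_2$-module of
quadratic elements $\rho\in\Ff$ with $\pi(\rho)\in\Theta^3$. Its highest weight
vectors of even weight $n$ and depth $d\ge2$ are spanned by elements
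$\mathrm R_{f,d}$, depending linearly and injectively on a cusp form $f$ of weight
$n-2d+2$, together with one Eisenstein element when $d\ge4$ is even and $n>2d$.
For $d=4$ and $n=k+4$ the latter is
\[\Eis_k=[e_4,e_k^{(2)}]-(k-3)\,[e_4^{(1)},e_k^{(1)}]+\tbinom{k-2}{2}\,[e_4^{(2)},e_k].\]
\item \textup{(Hain--Matsumoto \cite[\S25]{HM})} For each cusp form $f$ and each
$d\ge2$ there is $T_{f,d}\in\Ff^{\ge3}$, of the same weight and depth as
$\mathrm R_{f,d}$, such that $\mathrm R_{f,d}-T_{f,d}$ vanishes in $\uf$, hence in $\E$.
\end{enumerate}
\end{theo}

The main theorem of \cite{BS} is the case $d=3$ of ii), in $\E$. For $f$ running
through bases of cusp forms, choose any homogeneous $T_{f,d}\in\Ff^{\ge3}$ with
$\pi(T_{f,d})=\pi(\mathrm R_{f,d})$. Let $\If\subset\ker\pi$ be the ideal generated
by the $\mathrm R_{f,d}-T_{f,d}$ and their images under powers of $\eps_0$. Our main
result is the following.

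\begin{theo}\label{main}
In depths $d\le4$ and in all weights, $\ker\pi=\If$. In particular:
\begin{enumerate}[i)]
\item for no even $k\ge6$ does $\pi(\Eis_k)$ lie in $\pi(\Ff^{\ge3})$, so that a
congruence of Pollack of depth $4$ lifts if and only if it is cuspidal;
\item the representation $\uf\to\E$ is injective in depths $d\le4$.
\end{enumerate}
\end{theo}

The second result describes $\E$ by equations. The map $\Psi$ and the space $\pls$
are recalled in section~\ref{sec2}.

\begin{theo}\label{second}
The map $\Psi:\E\to\pls$ is an isomorphism in depth $4$. Moreover, if $g_{n,d}$ is
the dimension of $\pi(\Ff)$ in weight $n$ and depth $d$, then modulo $Y^5$
\begin{multline*}
\prod_{n,d}(1-X^nY^d)^{g_{n,d}}\equiv1-\frac{X^4(Y+Y^2+Y^3)+X^6Y^4}{1-X^2}\\
+\frac{X^{14}\bigl(Y^2+(1+X^2)Y^3+(1+X^2+X^4)Y^4\bigr)}{(1-X^4)(1-X^6)}.
\end{multline*}
\end{theo}

For instance $g_{n,4}=1,2,4,6,9,13,17,23,30$ for $n=6,8,\dots,22$.

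The proofs have three steps. In section~\ref{sec2} we express the filtration
$\Theta$ through the poles of moulds. In section~\ref{sec3} we view moulds as
cochains on the Voronoi complex and state two theorems about these cochains, one
combinatorial and one cohomological, whose proofs occupy the appendices.
Section~\ref{sec4} deduces the main results.

\section{A reformulation in terms of poles}\label{sec2}

\subsection{Properties of moulds}

A \emph{mould} of depth $d$ is here a rational function $F(u_1,\dots,u_d)$. We put
$u_0=-u_1-\dots-u_d$ and read indices modulo $d+1$. The mould is
\emph{push-invariant} if it is unchanged by $u_i\mapsto u_{i+1}$. It is
\emph{alternal} if its sum over the shuffles of $(u_1,\dots,u_r)$ with
$(u_{r+1},\dots,u_d)$ vanishes for $0<r<d$. Write
\[F[p_0,\dots,p_d]=F(p_1-p_0,\dots,p_d-p_{d-1}),\]
so that push-invariance is cyclic symmetry in the points $p_i$. We call $F$
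\emph{bialternal} if both $F$ and $F[0,p_1,\dots,p_d]$ are alternal. The space
$\pls$ consists of the bialternal moulds, even if $d=1$, for which
$u_0u_1\cdots u_dF$ is a polynomial. They are all even and push-invariant
\cite[\S2.5]{S}.

Let $D\in\Der^0$ have depth $d\ge1$. Expand $D(a)$ in the letters
$C_i=\ad(a)^{i-1}(b)$, replace $C_{i_1}\cdots C_{i_d}$ by
$\prod_j(-u_j)^{i_j-1}$, and divide by $-u_0u_1\cdots u_d$. The result is the mould
$\Psi(D)$. If $D$ has weight $n$, it is homogeneous of degree $n-2d$. We take the
following facts from \cite[\S\S2--3]{BS}.
\begin{itemize}
\item The map $\Psi$ is a bijection onto the alternal push-invariant moulds $F$ for
which $u_0\cdots u_dF$ is a polynomial.
\item It carries the bracket of derivations to Ecalle's bracket $\ari$.
\item It sends $\eps_k$ to $U_{k-2}=u_1^{k-2}$, and $\U=\Psi(\E)$ is contained in $\pls$.
\end{itemize}
For push-invariant moulds $A$ and $B$ of depths $r$ and $d-r$, the defining formula
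\cite[(A.1)]{BS} of the bracket becomes
\begin{equation}\label{ari}
\ari(A,B)=\sum_{i=0}^d\lu(A,B)(u_{i+1},\dots,u_{i+d}),
\end{equation}
where
$\lu(A,B)=A(u_1,\dots,u_r)B(u_{r+1},\dots,u_d)-B(u_1,\dots,u_{d-r})A(u_{d-r+1},\dots,u_d)$.

The next lemma comes from the calculation underlying Pollack's theorem.

\begin{lem}\label{symbol}\leavevmode
\begin{enumerate}[i)]
\item We have $[\Theta^r,\Theta^s]\subset\Theta^{r+s}$. The $\eps_k^{(j)}$ with
$k\ge2$ lie in $\Theta^1$ and are linearly independent modulo $\Theta^2$.
\item Every $D\in\Der^0$ of even weight and even depth $d\ge2$ lies in $\E+\Theta^3$.
\end{enumerate}
\end{lem}

\begin{proof}
The Lie algebra $\pf^1$ is free on the $\ad(b)^j\ad(a)^i[a,b]$. Thus
$\pf^r/\pf^{r+1}$ is the space of alternal polynomials in $r$ vector variables
$t_i=(a_i,b_i)$, on which $\ad(a)$ and $\ad(b)$ multiply by $\sum a_i$ and
$\sum b_i$. Let $D\in\Theta^r$. These two linear forms are coprime and
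$[a,D(b)]=[b,D(a)]$, so there is $Q\in\pf^r$ such that $D'=D+\ad(Q)$ sends $a$ and
$b$ into $\pf^{r+1}$. We call the class $q$ of $Q$ the symbol of $D$. It is
determined by $D(a)$ modulo $\pf^{r+1}$, and vanishes exactly when $D\in\Theta^{r+1}$.
The identity
\[[Q,[a,b]]=D'([a,b])=[D'(a),b]+[a,D'(b)]\]
shows that $q(t_0,\dots,t_{r-1})=q(t_1,\dots,t_r)$ when $\sum t_i=0$, that is, $q$ is
push-invariant.

The derivation $D'$ raises the filtration by $r$, and on the associated graded it
commutes with $\ad(a)$ and $\ad(b)$. The formula
\[[D_1,D_2]=[D_1',D_2']-\ad\bigl(D_1'(Q_2)-D_2'(Q_1)-[Q_1,Q_2]\bigr)\]
therefore proves the first claim. It also shows that if $D_1,D_2\in\Theta^1$ have
symbols $f,g$, then $[D_1,D_2]$ has symbol
\begin{equation}\label{symb2}
-\sum_{i\bmod3}\bigl(f(t_i)g(t_{i+1})-g(t_i)f(t_{i+1})\bigr),\qquad t_0=-t_1-t_2.
\end{equation}
The symbol of $\eps_k^{(j)}$ is a non-zero multiple of $a_1^{k-2-j}b_1^j$. This
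finishes i), and reduces ii) to the case $D\in\Theta^2$.

The symbol of $D$ then lies in the space $V$ of polynomials in $t_1,t_2$ of a given
even total degree and of degree $d-2$ in $b_1,b_2$. Suppose that it is not a sum of
expressions \eqref{symb2} with $f$ and $g$ even. Then some non-zero linear form on $V$
is push-invariant, antisymmetric, and zero on all polynomials even in $t_1$. The
push, the transposition and $t_1\mapsto-t_1$ generate $\GL_2(\Z)$, so this form
transforms by the determinant. By Zariski density it is $\SL_2$-invariant. But the
$\SL_2$-invariants of $V$ are multiples of $(a_1b_2-a_2b_1)^{d-2}$, which is even in
$t_1$. So the form is zero, a contradiction.
\end{proof}

\begin{defi}
A \emph{one-pole mould} is an element of $\sum_{i=0}^du_i^{-1}\C[u_1,\dots,u_d]$.
\end{defi}

\begin{lem}\label{onepole}
A derivation $D\in\Der^0$ of depth $d\ge2$ lies in $\Theta^{d-1}$ if and only if
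$\Psi(D)$ is a one-pole mould.
\end{lem}

\begin{proof}
Put $A=u_0\cdots u_d\Psi(D)$. The second condition says that $A$ lies in the ideal
generated by the products $\prod_{j\ne i}u_j$. For $d=2$ both conditions always
hold, because $A$ is antisymmetric in $u_0,u_1,u_2$ and so has no term of degree
less than $2$.

Let $d\ge3$. By the previous proof, $D\in\Theta^{d-1}$ if and only if
$D(a)\in\pf^{d-1}$. This means that each word of $D(a)$ contains $C_1$ at most once,
or again that $A$ vanishes on $u_i=u_j=0$ for $1\le i<j\le d$. Elements of the ideal
have this property. Conversely, if $A$ has it, then push-invariance extends it to
$i=0$. Restricting to $u_0=0$ gives $A=Bu_1\cdots u_d+u_0A'$. The polynomial $A'$
still vanishes on $u_i=u_j=0$ for $1\le i<j\le d$, so each of its monomials omits at
most one variable.
\end{proof}

\subsection{Theorems of Goncharov and of Hain and Matsumoto}

We need two more results from the literature.

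\begin{theo}[{\cite[Thm.~2.6]{G1}, see also \cite[\S7]{B1}}]\label{gon}
The Lie algebra generated by $U_2,U_4,\dots$ has no homology in depth $3$.
\end{theo}

\begin{theo}[{\cite{HM}, see also \cite[\S5]{D}}]\label{zthree}
There is a non-zero $\mathfrak{sl}_2$-invariant derivation $z_3\in\Der^0$ of weight
$6$ such that $[z_3,\E]\subset\E$.
\end{theo}

The parts of $\Lie[a,b]$ of degrees $7$ and $8$ have dimensions $18$ and $30$, so
$\Der^0$ has dimension $2\cdot18-30=6$ in weight $6$. It is spanned there by $z_3$ and
the five $\eps_6^{(j)}$. Hence every element of weight $6$ normalizes $\E$. Consider the
even push-invariant one-pole mould\footnote{This mould appears in Brown's \cite{B3}.}
\[z=\frac43+\frac{u_0}{u_2}+\frac{u_2}{u_0}+\frac{u_1}{u_3}+\frac{u_3}{u_1}.\]
Its shuffle sum is $4+\sum_{i\ne j}u_i/u_j=0$. So it is the mould of a derivation of
weight $6$, which lies in $\Theta^2$ by Lemma~\ref{onepole}. Therefore
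\begin{equation}\label{Zm}
Z_m=\ari(U_m,z)\in\Psi(\E\cap\Theta^3)\qquad(m\ge0\text{ even}).
\end{equation}
However, $z$ is not bialternal. In the second shuffle sum the fractions cancel in
pairs, leaving
\begin{equation}\label{defect}
z[p_0,p_1,p_2,p_3]+z[p_0,p_2,p_1,p_3]+z[p_0,p_2,p_3,p_1]=4.
\end{equation}

\section{Voronoi cochains}\label{sec3}

\subsection{Definition}

Let $\Lambda$ be a lattice of rank $d\le4$, and let $\X$ be the cone of positive
definite elements of $\Sym^2\Lambda_\R$. The perfect cone decomposition of Voronoi
cuts $\X$ into \emph{cells}, which are cones spanned by the squares of finitely many
primitive vectors $\pm v$. We write $v\in\sigma$ for the vectors of the cell
$\sigma$, and we discard all faces that do not meet $\X$. An oriented simplicial cell
is written as an exterior product $[v_1]\cdots[v_j]=[v_1,\dots,v_j]$, with
$[-v]=[v]$. The boundary $\partial$ is the usual alternating sum.

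A connected graph on an affine basis $p_0,\dots,p_d$ of $\Lambda$ defines a simplicial
cell, with one vector $p_i-p_j$ for each edge. For $d\le4$, all cells of dimension at
most $8$ arise in this way.\footnote{See \cite{LS,EGS}. In rank $4$ there are
$1,3,4,4,2$ orbits of cells of dimensions $4,\dots,8$, and the graphs account for all
of them.} A graph with a cut vertex gives a \emph{decomposable} cell, which is a
product of cells of complementary sublattices. The top cell in rank $3$ is the complete
graph $K_4$. In rank $4$, the only decomposable cells of dimension at least $7$ are the
products $[w]K_4$, and the indecomposable cells of dimension at most $8$ are these:
\begin{itemize}
\item dimension $5$: the pentagon;
\item dimension $6$: the \emph{house} (a pentagon with one chord) and $K_{2,3}$;
\item dimension $7$: the \emph{fan} (a triangulated pentagon), the \emph{book} (three
triangles sharing an edge, its \emph{spine}), and $K_4'$ (the graph $K_4$ with one edge
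subdivided);
\item dimension $8$: the \emph{wheel} with four spokes, and $K_4''$ (the graph $K_4'$
with the original edge put back).
\end{itemize}

We regard vectors of $\Lambda$ as linear polynomials in $\Sym\Lambda_\C$.

\begin{defi}
Let $C^j(d)$ be the space of $\GL(\Lambda)$-equivariant cochains $\phi$ on the oriented
cells of dimension $j$ such that
\[\phi(\sigma)\in R(\sigma)=\sum_{v\in\sigma}v^{-1}\Sym\Lambda_\C .\]
These form a complex for $\delta\phi=\phi\circ\partial$. Let $C_\pol(d)$ be the
subcomplex of polynomial cochains.
\end{defi}

Modulo polynomials the sum defining $R(\sigma)$ is direct, so each value has a
well-defined polar part along each $v$. The complexes are graded by the degree $m$ of
the values. Only even $m\ge0$ occur, since $-1$ fixes every cell.

The product of two cochains is $(\phi'\phi'')(\sigma)=\sum\phi'(\sigma')\phi''(\sigma'')$,
summed over the factorizations $\sigma=\sigma'\sigma''$ into cells of complementary
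sublattices of the appropriate ranks. It satisfies the condition on poles whenever one
factor is polynomial. On the decomposable cells of a given type, every cochain is a sum
of products.

\subsection{Moulds as cochains}

Let $u_1,\dots,u_d$ be a basis of $\Lambda$, and put $\omega=[u_0,\dots,u_d]$ and
$c_i=[u_i+u_{i+1}]$. Following Goncharov \cite{G1,G2}, we sum over the triangulations of
the polygon with sides $u_i$:
\[\Pi_1=[u_1],\qquad\Pi_2=\omega,\qquad\Pi_3=(c_0-c_1)\,\omega,\qquad
\Pi_4=\sum_{i=0}^4c_ic_{i+2}\,\omega .\]
These chains are invariant under $u_i\mapsto u_{i+1}$, and expanding the products gives
\begin{equation}\label{rec}
\Pi_d=[u_0]\sum_{0<r<d}\Pi_r(u_1,\dots,u_r)\,\Pi_{d-r}(u_{r+1},\dots,u_d)\qquad(d\ge2).
\end{equation}
In $\partial\Pi_d$ the faces obtained by deleting a chord cancel. Hence
\[\partial\Pi_d=\sum_{i=0}^d\ \sum_{0<r<d}
\Pi_r(u_{i+1},\dots,u_{i+r})\,\Pi_{d-r}(u_{i+r+1},\dots,u_{i+d}).\]
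Comparing with \eqref{ari}, we obtain for $\phi'\in C^{2r-1}(r)$ and
$\phi''\in C^{2(d-r)-1}(d-r)$
\begin{equation}\label{bracket}
\delta(\phi'\phi'')(\Pi_d)=\ari\bigl(\phi'(\Pi_r),\phi''(\Pi_{d-r})\bigr).
\end{equation}

To an even, alternal, push-invariant one-pole mould $F$ of depth $d\le3$ we attach a
cochain $\phi_F\in C^{2d-1}(d)$ with $\phi_F(\Pi_d)=F$. For $d\le2$ this equation is the
definition. It identifies $C^1(1)$ with the span of $U_0,U_2,\dots$, and, by
Lemmas~\ref{symbol} and~\ref{onepole}, it identifies $C^3(2)$ with the depth $2$ part
of $\U$.

For $d=3$, the square $\omega$ has three possible chords $c=[u_0+u_i]$. The equation and
its permutations prescribe the differences of the three values $\phi_F(c\,\omega)$, and
alternality makes these prescriptions consistent. We require the three values to add up
to zero. Then $\phi_F(c\,\omega)$ \emph{has no pole along the chord $c$}.

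We orient $K_4$ as $c_1c_0\,\omega$. This orientation is canonical, because permutations
of the four vertices act evenly on the six edges. So $\partial K_4$ is the sum of the
chains $\Pi_3$ of the three Hamiltonian circuits, and by \eqref{defect}
\begin{equation}\label{K4}
\delta\phi_F=0\ \text{ if $F$ is bialternal},\qquad\delta\phi_z(K_4)=4.
\end{equation}

\subsection{Two theorems on cochains}

The first theorem compares moulds and cochains in rank $4$. For polynomial cochains it
is essentially Goncharov's comparison of the modular and Voronoi complexes \cite{G2}. We
need control of the poles, and give a direct proof in Appendix~\ref{appA}.

\begin{theo}\label{comb}\leavevmode
\begin{enumerate}[i)]
\item Let $\beta\in C^7(4)$ be a cocycle that vanishes on $\Pi_4$ and on the cells
$[w]K_4$, and whose value on a book has no pole along the spine. Then
$\beta=\delta\eta$ for some $\eta\in C^6(4)$ vanishing on all decomposable cells.
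\item For each bialternal one-pole mould $F$ of depth $4$, there is a cocycle
$\beta\in C^7(4)$ that vanishes on the cells $[w]K_4$ and satisfies $\beta(\Pi_4)=F$.
\item If $\psi\in C^5(4)$ and $\delta\psi$ vanishes on all products $\Pi_1\Pi_3$ and
$\Pi_2\Pi_2$, then $\psi$ agrees with a cocycle on the cells $\Pi_1\Pi_1\Pi_2$.
\end{enumerate}
\end{theo}

The second theorem contains the arithmetic of the problem. It is proved in
Appendix~\ref{appB}.

\begin{theo}\label{coh}
The following hold in each even degree $m\ge0$.
\begin{enumerate}[i)]
\item $H^5(C(3))=0$.
\item There is a cocycle $G\in C^7_\pol(4)$ with $G([w]K_4)=w^m$ and $G(\Pi_4)=0$, whose
class spans $H^7(C(4))$.
\item If $m>0$, then this class is non-zero, $H^6(C(4))=0$, and
$\dim H^5(C(4))\le s_{m+2}+s_{m+4}$.
\end{enumerate}
\end{theo}

\section{Proof of the main results}\label{sec4}

Let $\rho\in\Ff$ have weight $n$ and depth $d\le4$, and suppose that
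$\pi(\rho)\in\Theta^3$. By Lemma~\ref{symbol}~i), the linear part of $\rho$ is zero and
its quadratic part is one of Pollack's congruences. Theorem~\ref{known} then gives
\begin{equation}\label{reduce}
\rho\equiv c\,\Eis_{n-4}+\rho'\pmod\If,\qquad\rho'\in\Ff^{\ge3},
\end{equation}
where the first term is present only if $d=4$ and $n\ge10$.

Suppose moreover that $\pi(\rho)=0$. If $d\le2$ or $n\le8$, then $\rho'=0$. If $d=3$,
then $\rho'$ is a relation between the $\eps_k$ with $k\ge4$, and by Theorem~\ref{gon} it
follows from relations of depth $2$. So $\ker\pi=\If$ in these cases. The remaining case
rests on the next statement.

\begin{prop}\label{key}
Let $m>0$ be even, and let $\rho\in\Ff^{\ge3}$ have depth $4$ and weight $m+8$. If
$\Psi(\pi(\rho))=\lambda Z_m$ for some $\lambda\in\C$, then $\lambda=0$ and $\rho\in\If$.
\end{prop}

\begin{proof}
Each monomial of $\rho$ has at most one letter of depth greater than $1$. By the Jacobi
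identity, $\rho=\sum_i[e_{k_i},\rho_i]$, where the $\rho_i$ are sums of brackets of total
depth $3$. Let $A_i$ and $B_i$ be the moulds of $e_{k_i}$ and $\rho_i$. Since
$\pi(\rho_i)\in\E\cap\Theta^2$, the $B_i$ are bialternal one-pole moulds. Put
\[\phi=\sum_i\phi_{A_i}\phi_{B_i}-\lambda\,\phi_{U_m}\phi_z\in C^6(4),\qquad
\beta=\delta\phi-4\lambda G.\]

We check the hypotheses of Theorem~\ref{comb}~i). By \eqref{bracket}, $\beta(\Pi_4)=0$. By
\eqref{K4}, $\delta\phi([w]K_4)=-\phi([w]\,\partial K_4)=4\lambda w^m$, so
$\beta([w]K_4)=0$. In each decomposable face of a book the spine is the chord of a square,
so $\beta$ has no pole along it. Hence $\beta=\delta\eta$, with $\eta$ zero on decomposable
cells.

Now $4\lambda G=\delta(\phi-\eta)$, and Theorem~\ref{coh}~iii) forces $\lambda=0$. Then
$\phi-\eta$ is a cocycle, and the same theorem gives $\phi-\eta=\delta\psi$ for some
$\psi\in C^5(4)$. On the cells $\Pi_1\Pi_1\Pi_2$, write $\psi$ as a sum of products
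$\phi_A\phi_B\phi_C$, with $A,B$ even polynomials of depth $1$ and $C\in\U$ of depth $2$.
Evaluate $\phi-\eta=\delta\psi$ on the products $\Pi_1\Pi_3$ and $\Pi_2\Pi_2$. The Leibniz
rule for $\partial$ and \eqref{bracket} yield, in $\bigwedge^2\U$,
\begin{equation}\label{CE}
\sum_iA_i\wedge B_i=\sum\bigl(\ari(A,B)\wedge C+\ari(B,C)\wedge A+\ari(C,A)\wedge B\bigr).
\end{equation}

Let $\mathfrak P=\C e_2\oplus\Ff/\If$, with $e_2$ central and mapping to $U_0$. We have
seen that $\mathfrak P\to\U$ is injective in depths at most $3$, and its image contains all
the moulds in \eqref{CE}. So \eqref{CE} holds in $\bigwedge^2\mathfrak P$. Apply the bracket
of $\mathfrak P$. The left side becomes the class of $\rho$, and the right side vanishes by
the Jacobi identity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $d=4$ and $n=m+8$ with $m>0$. By \eqref{Zm} we may apply \eqref{reduce} to a preimage
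of $Z_m$ in $\Ff$. The coefficient of $\Eis_{n-4}$ is then non-zero, since otherwise
Proposition~\ref{key} would be contradicted with $\lambda=1$. Thus the mould of
$\pi(\Eis_{n-4})$ is a non-zero multiple of $Z_m$ modulo $\Psi(\pi(\Ff^{\ge3}))$. A second
use of the proposition shows that $\pi(\Eis_{n-4})\notin\pi(\Ff^{\ge3})$, which is i).

If $\rho\in\ker\pi$, it follows that $c=0$ in \eqref{reduce}. The proposition with
$\lambda=0$ then gives $\rho'\in\If$, so $\ker\pi=\If$. Finally, if we choose the $T_{f,d}$
as in Theorem~\ref{known}~ii), then $\If$ maps to zero in $\uf$, and ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{second}]
Let $F\in\pls$ be homogeneous of depth $4$ and degree $m$. By Lemmas~\ref{symbol}
and~\ref{onepole} we may subtract an element of $\U$ and assume that $F$ is a one-pole mould.
Take $\beta$ as in Theorem~\ref{comb}~ii), and write $\beta=4\lambda G+\delta\phi$ by
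Theorem~\ref{coh}~ii). Put $\phi'=\phi-\lambda\phi_{U_m}\phi_z$. Then
\[F=\delta\phi'(\Pi_4)+\lambda Z_m,\qquad\delta\phi'([w]K_4)=0.\]
By the second equation, on the cells of the products $\Pi_1\Pi_3$ the cochain $\phi'$ is a
sum of terms $\phi_A\chi$, with $\chi\in C^5(3)$ a cocycle. Each $\chi$ is a coboundary by
Theorem~\ref{coh}~i), so $\chi(\Pi_3)\in\U$ by \eqref{bracket}. On the cells $\Pi_2\Pi_2$,
the factors of $\phi'$ also have their moulds in $\U$. Applying \eqref{bracket} again,
together with \eqref{Zm}, we get $F\in\U$.

Let $\gf=\pi(\Ff)$. The product in the statement is the Euler characteristic of the homology
of $\gf$. By Lemma~\ref{symbol}~i) and Theorem~\ref{main}, the two fractions count
$H_1(\gf)$ and $H_2(\gf)$ up to depth $4$; the relations are minimal because their quadratic
parts are independent. It remains to show that $H_3(\gf)$ and $H_4(\gf)$ vanish in this range.

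By Theorem~\ref{gon} there is no non-zero $3$-cycle of depth $3$. Contracting a $4$-cycle of
depth $4$ with any linear form on the depth $1$ part gives such a cycle, so there is no
non-zero $4$-cycle either. In depth $4$ and weight $m+8$, where we may assume $m>0$, the
$3$-chains of $\C\eps_2\oplus\gf$ are the cochains on the cells $\Pi_1\Pi_1\Pi_2$, and the
$4$-chains form $C^4(4)$. As in \eqref{CE}, the differentials correspond up to sign.
Theorems~\ref{comb}~iii) and~\ref{coh}~iii) therefore give
\[\dim H_3(\C\eps_2\oplus\gf)\le\dim H^5(C(4))\le s_{m+2}+s_{m+4}\]
in this bidegree. By the K\"unneth formula the left side is the dimension of
$H_3(\gf)\oplus\bigl(\eps_2\wedge H_2(\gf)\bigr)$. In depth $3$ and weight $m+6$, the space
$H_2(\gf)$ already has dimension $s_{m+2}+s_{m+4}$. Hence $H_3(\gf)$ vanishes in depth $4$.
\end{proof}

\appendix

\section{Proof of Theorem~\ref{comb}}\label{appA}

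A house or a fan contains a unique pentagon. Fix a pentagon $\omega=[u_0,\dots,u_4]$. Its
possible chords are the ten elements $[u_i+u_j]$, and $c\,c'\omega$ is a fan exactly when $c$
and $c'$ correspond to disjoint pairs. So the houses and fans on $\omega$ are the vertices
and edges of a Petersen graph. Deleting a side of the pentagon from a fan creates a cut
vertex, so modulo decomposable cells
\[\partial(c\,c'\omega)\equiv c'\omega-c\,\omega .\]
The chains obtained from $\Pi_4$ by permuting the $u_i$ are, up to sign, the twelve
$5$-cycles of the Petersen graph. They span its cycle space, which has dimension $6$; indeed
six of them are the faces of an embedding in the projective plane.

\medskip
\noindent\emph{Proof of i).} The function $\beta(c\,c'\omega)$ on edges vanishes on all cycles,
so it equals $h(c')-h(c)$ for a function $h$ on vertices. Normalize $h$ to vanish at one
vertex. For each chord $c$, the polar part of $h$ along $c$ is constant on the complement of
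the vertex $c$, which is connected. Subtracting these ten constants, we get
$h(c)\in R(c\,\omega)$ for all $c$. After averaging over the finite stabilizer of the pentagon,
the formula $\eta(c\,\omega)=h(c)$ defines an equivariant cochain on houses.

Each cell $\kappa$ of type $K_{2,3}$ lies in a unique book $c\,\kappa$, and is its only
indecomposable face. Put $\eta(\kappa)=\beta(c\,\kappa)$, which lies in $R(\kappa)$ by
hypothesis. Let $\eta$ vanish on decomposable cells.

The cocycle $\beta-\delta\eta$ now vanishes on fans, on books and on the cells $[w]K_4$. Each
cell $K_4'$ lies in a unique cell $K_4''$, whose other faces are four fans, one book and two
cells $[w]K_4$. So $\beta-\delta\eta$ vanishes on $K_4'$ as well.

\medskip
\noindent\emph{Proof of ii).} The chains $\Pi_r$ have odd degree, so the sum in \eqref{rec} is
half a commutator. By induction, $\Pi_d(u_1,\dots,u_d)$ is alternal. The span of the $24$
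orderings of $u_1,\dots,u_4$ modulo alternality has dimension $6$, so it maps isomorphically
onto the cycle space. Thus $F$ defines a linear map from the cycle space to $R(\omega)$. It is
equivariant because $F$ is even and push-invariant. Extend it equivariantly to all edges. This
defines $\beta$ on fans, with no poles along the chords.

Let $\beta$ vanish on books and on the cells $[w]K_4$, and define it on $K_4'$ by the condition
$\delta\beta(K_4'')=0$. The restored edge belongs to no pentagon of $K_4''$, so the condition on
poles is met.

It remains to treat a wheel, with hub $p_0$ and rim $p_1,\dots,p_4$. Its boundary consists of
four fans and four cells $K_4'$. Cancel the latter by adding the boundaries of the corresponding
cells $K_4''$, with signs; these are graphs on the same five points. We obtain a cycle made of
fans, books and decomposable cells. Among these only fans have houses as faces, so the fans on
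each pentagon form a cycle of its Petersen graph.

The pentagons that occur are the four Hamiltonian circuits of the wheel. Only their five
diagonals occur as chords, so each of these cycles is a multiple of the corresponding $\Pi_4$.
Rotation of the rim permutes the eight edges evenly, so the four multiples are equal. Hence the
value of $\delta\beta$ on the wheel is a multiple of
\begin{multline*}
F[p_4,p_0,p_1,p_2,p_3]+F[p_4,p_1,p_0,p_2,p_3]\\
+F[p_4,p_1,p_2,p_0,p_3]+F[p_4,p_1,p_2,p_3,p_0],
\end{multline*}
which is zero since $F$ is bialternal.

\medskip
\noindent\emph{Proof of iii).} For a square $\omega$, the value $\delta\psi([w]\,c\,\omega)$ does
not depend on the chord $c$, and so has no pole along it. By changing $\psi([w]\,\omega)$ we
make $\delta\psi$ vanish on all decomposable cells. The identity $\delta\delta\psi=0$ on books
then shows that $\delta\psi$ vanishes on $K_{2,3}$. On fans, it shows that the value of
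$\delta\psi$ on a house does not depend on the chord. Changing $\psi$ on pentagons, we reach
$\delta\psi=0$.\qed

\section{Proof of Theorem~\ref{coh}}\label{appB}

Write $S^k$ for the $k$-th symmetric power of the standard representation. We use the following
computations. The sources state them in cohomology; the dimensions in homology are the same, by
duality and the automorphism $g\mapsto{}^tg^{-1}$.

\begin{theo}\label{input}
Let $m\ge0$ be even.
\begin{enumerate}[i)]
\item \textup{(\cite[Thm.~1.1]{Ho})} The space $H_i(\GL_4(\Z),S^m\otimes\det)$ has dimension
$s_{m+4}+1$ for $i=3$, and vanishes otherwise.
\item \textup{(\cite[\S6]{BHHM}, \cite{Ho})} The homology of $\GL_3(\Z)$ with algebraic
coefficients vanishes in degree $1$ and in degrees above $3$, and
$H_3(\GL_3(\Z),S^{m+1}\otimes\det)=0$. If $m>0$, then $H_i(\GL_3(\Z),S^1\otimes S^{m+1})$ has
dimension $s_{m+4}$ for $i=2$ and $s_{m+2}+s_{m+4}$ for $i=3$.
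\end{enumerate}
\end{theo}

\subsection{The residue sequence}

Let $\Gamma=\GL(\Lambda)$, let $x\in\Lambda$ be primitive, and let $\Gamma_x$ be the stabilizer
of $\Z x$. Let $\X_x$ be the union of the relative interiors of the cells containing $x$. It is
open in $\X$.

\begin{lem}[cf.~\cite{AM}]
The space $\X_x$ is contractible.
\end{lem}

\begin{proof}
The translations $q\mapsto q+\tau x^2$ with $\tau\ge0$ preserve $\X_x$, and $\X$ is convex. So
it suffices to show that they eventually carry any compact subset of $\X$ into $\X_x$. The cells
are the normal cones of the polyhedron of quadratic forms $g$ that are at least $1$ on
$\Lambda\setminus0$. Thus $q\in\X_x$ exactly when every vertex minimizing $\langle g,q\rangle$
has $g(x)=1$. Fix a vertex $g_0$ with $g_0(x)=1$. A vertex $g$ that is minimizing for
$q+\tau x^2$ satisfies
\[\langle g,q\rangle+\tau\,(g(x)-1)\le\langle g_0,q\rangle .\]
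For $q$ in a compact set this leaves finitely many vertices, and it forces $g(x)=1$ when $\tau$
is large.
\end{proof}

Put $\nu=\dim\X=d(d+1)/2$. The groups $\Gamma$ and $\Gamma_x$ act on the contractible manifolds
$\X$ and $\X_x$ with finite stabilizers, finitely many orbits of cells, and orientation character
$\det^{d+1}$. By Poincar\'e duality, equivariant cochains of degree $j$ compute group homology in
degree $\nu-j$, twisted by this character. Set
\[M=S^m\otimes\det{}^{d+1},\qquad M'=x^{-1}S^{m+1}\otimes\det{}^{d+1}.\]

A $\Gamma_x$-equivariant cochain on the cells containing $x$ can be extended by zero and summed
over $\Gamma/\Gamma_x$. For values in $S^m$ this gives a map to $C_\pol(d)$, which induces the
natural map $H_*(\Gamma_x,M)\to H_*(\Gamma,M)$. For values in $x^{-1}S^{m+1}$ it gives a map to
$C(d)$. On the quotients it is an isomorphism, by uniqueness of polar parts. We obtain an exact
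sequence
\begin{equation}\label{les}
H_{\nu-j}(\Gamma,M)\to H^j(C(d))\to H_{\nu-j}(\Gamma_x,M'/M)
\xrightarrow{\ \Delta\ }H_{\nu-j-1}(\Gamma,M)\to\cdots
\end{equation}
in which $\Delta$ is the connecting map of $0\to M\to M'\to M'/M\to0$ for $\Gamma_x$, followed by
the natural map.

Let $Q=\Lambda/\Z x$. The unipotent radical $N=\mathrm{Hom}(Q,\Z x)$ of $\Gamma_x$ acts trivially
on $M'/M$, and $H_i(N)=\bigwedge^iQ^*$. Because of the reflection $x\mapsto-x$, only the indices
$i\equiv d\bmod2$ contribute to the Hochschild--Serre spectral sequence.

For $d=3$, this bounds $H_1(\Gamma_x,M'/M)$ by $H_0(\GL_2(\Z),Q^*\otimes S^{m+1})$, which is zero
for $m>0$ and a line for $m=0$. In the latter case $\Delta$ is non-zero: by \eqref{K4}, it sends
the polar part of $\phi_z$ to a generator of $H^6(C_\pol(3))=H_0(\Gamma,\C)$. Since
$H_1(\Gamma,M)=0$, part i) of the theorem follows from \eqref{les}.

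From now on $d=4$. The indices $i=0,2$ contribute the homology of $\GL_3(\Z)$ with coefficients
in $S^{m+1}\otimes\det$ and in $S^1\otimes S^{m+1}$. Writing $h_i=\dim H_i(\Gamma_x,M'/M)$, we get
from Theorem~\ref{input}
\begin{equation}\label{bounds}
h_3=0,\qquad\text{and for $m>0$:}\quad h_4\le s_{m+4},\quad h_5\le s_{m+2}+s_{m+4}.
\end{equation}
To understand $\Delta$, we now construct a basis of $H_3(\Gamma,M)=H^7(C_\pol(4))$.

\subsection{Two families of classes}

We view points of $\X$ as scalar products on $\Lambda_\R$, by inverting the forms. For each
decomposition $\Lambda=\Z w\oplus\Lambda'$, the scalar products making it orthogonal form a closed
submanifold of dimension $7$, which we call a \emph{sheet}. It is the sum of the cells $[w]K_4$
with $K_4$ in $\Lambda'$.

For a polynomial $7$-cocycle $\beta$, let $\xi(\beta)$ be the coefficient of $w^m$ in
$\beta([w]K_4)$, read modulo $\Lambda'$. Up to a non-zero constant, $\xi$ is the intersection
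pairing with the locally finite sum of all sheets, each weighted by this coefficient. In
particular it is a linear form on $H_3(\Gamma,M)$.\footnote{Studying such a modular symbol through
its boundary is a familiar device in the theory of Eisenstein cohomology, used by Harder and by
Mahnkopf.} To compute it, we use that a shortest non-zero vector of an orthogonal direct sum lies
in one of the summands.

\begin{lem}\label{torus}
The image of $[N]\otimes x^m\in H_3(N,M)$ in $H_3(\Gamma,M)$ is represented, up to a non-zero
factor, by a cocycle $G$ with $G([w]K_4)=w^m$ and $G(\Pi_4)=0$. In particular it is non-zero.
\end{lem}

\begin{proof}
Represent the fundamental class $[N]\in H_3(\Gamma_x,\det)$ by a $\Gamma_x$-invariant scalar
$7$-cocycle $g_x$ on the cells containing $x$. Let $g_v$ be its translate to the line $\Z v$. The
class in question is that of $G=\sum_{\pm v}g_v\,v^m$.

The class $[N]$ is carried by the torus $N\backslash N_\R\,q$, for any $q\in\X$. Choose $q$ so that
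$x$ is very short and the induced scalar product on $Q$ is orthogonally indecomposable. At a point
of a sheet, $x$ lies in one of the two summands, and indecomposability forces $w=\pm x$. The
complements of $\Z x$ form one $N$-orbit, so the torus meets the sheets with $w=\pm x$ in exactly
one point, transversally, and meets no other sheet. The cells $[x]K_4$ form one $\Gamma_x$-orbit,
and so do the cells $[w]K_4$ with $x\in K_4$. Hence $g_x$ is a non-zero constant on the former and
vanishes on the latter. After scaling, $G([w]K_4)=w^m$, so $\xi(G)=1$.

The permutation $u_i\mapsto u_{-i}$ preserves $[u_0,\dots,u_4]$ and reverses $\sum c_ic_{i+2}$.
Thus every reflection of the pentagon sends $\Pi_4$ to $-\Pi_4$. Each side or diagonal $v$ is fixed
by a reflection, so $g_v(\Pi_4)=0$ for all $v$.
\end{proof}

Complete $x$ to a basis $x,y,t,w$ of $\Lambda$. Let $\Lambda_0=\Z x\oplus\Z y$, and let
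$J\subset\Gamma_x$ be the group fixing $x$ and $y$. It is the semi-direct product of
$\GL(\Lambda/\Lambda_0)=\GL_2(\Z)$ with a lattice in the abelian Lie algebra
$\mathfrak n=\langle x\partial_t,y\partial_t,x\partial_w,y\partial_w\rangle$. By Kostant's theorem
\cite{K}, the highest weights of $H_i(\mathfrak n,S^k)$ for
$\GL(\Lambda_0)\times\GL(\Lambda/\Lambda_0)$ are
\begin{equation}\label{kostant}
\begin{aligned}
i=1:&\quad(1,0\,|\,k,-1),\\
i=2:&\quad(1,1\,|\,k,-2)\ \text{ and }\ (k+2,0\,|\,{-1},-1),\\
i=3:&\quad(k+2,1\,|\,{-1},-2).
\end{aligned}
\end{equation}
The group $\GL_2(\Z)$ has homology only in degrees $0$ and $1$. It has none in degree $1$ for a
character, and none at all if $-1$ acts by $-1$. Therefore
\[H_3(J,S^k\otimes\det)=H_1(\GL_2(\Z),S^{k+2}\otimes\det).\]

For $k=m+1$ this vanishes, that is, $H_3(J,M')=0$. For $k=m$ it is, by Poincar\'e duality, the
space of even period polynomials of weight $m+4$. For a normalized cuspidal eigenform $f$ of that
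weight, let $\gamma_f\in H_3(\Gamma,M)$ be the image of its even period polynomial $r_f^+(t,w)$.

\begin{lem}\label{cusp}
The class $\gamma_f$ is non-zero and lies in the image of $\Delta$.
\end{lem}

\begin{proof}
Since $H_3(J,M')=0$, the image of $H_3(J,M)$ in $H_3(\Gamma_x,M)$ dies in $H_3(\Gamma_x,M')$. So it
comes from $H_4(\Gamma_x,M'/M)$, which proves the second claim.

We now compute $\xi(\gamma_f)$. For $\ell=\alpha t+\beta w$, put
$\partial_\ell=\beta\partial_t-\alpha\partial_w$. The constituent $(1,1\,|\,m,-2)$ of
$H_2(\mathfrak n,S^m)$ is realized by the equivariant map
\begin{equation}\label{cycle}
\ell^{m+2}\longmapsto(x\partial_\ell\wedge y\partial_\ell)\otimes\ell^m.
\end{equation}
Indeed the right side is a cycle, and it is not a boundary because it has degree only $2$ in $x,y$.

Consider the scalar products that restrict to a fixed small hexagonal one on $\Lambda_0$ and induce
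one of determinant $1$ on $\Lambda/\Lambda_0$. Modulo $J$ they form a bundle of $4$-tori over the
orbifold $\GL_2(\Z)\backslash\mathfrak H$, where $\mathfrak H$ is the upper half-plane. This bundle
computes the homology of $J$, and our class is carried by its part over a compact set.

Over that set, if the hexagonal product is small enough, the shortest vectors of $\Lambda$ are those
of $\Lambda_0$. No two of them are orthogonal, so every sheet that is met has
$\Lambda_0\subset\Lambda'$. Up to $J$, the only such sheet is that of $\Z w\oplus\langle x,y,t\rangle$.
It is defined by $w\perp x$, $w\perp y$, $w\perp t$, and it meets the bundle transversally. The
intersection lies over the geodesic $t\perp w$ of $\mathfrak H$, which joins $0$ to $\infty$. In each
fibre it is the $2$-torus whose dual class is the coefficient of $x\partial_w\wedge y\partial_w$.

Hence, up to a non-zero constant, $\xi$ restricts on $H_3(J,M)$ to the modular symbol $\{0,\infty\}$
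weighted by the coefficient of $(x\partial_w\wedge y\partial_w)\otimes w^m$. On \eqref{cycle} this
coefficient is $\alpha^2\beta^m$. So $\xi(\gamma_f)$ is a non-zero multiple of the coefficient of
$t^2w^m$ in $r_f^+$, and thus of $L(f,m+1)$. The weight $m+4$ is at least $12$, so $m+1$ lies in the
region of absolute convergence of the Euler product. Therefore $L(f,m+1)\ne0$.
\end{proof}

\subsection{Hecke operators}

\begin{lem}\label{basis}
The classes $\gamma_f$ and $[G]$ form a basis of $H_3(\Gamma,M)$.
\end{lem}

\begin{proof}
Extend $M$ to $\GL_4(\Q)$ by reading the twist as the sign of the determinant. Let $T_p$ be the Hecke
operator that sums over the lattices containing a given one with index $p$. In this normalization,
$T_p$ acts on $H_0(\GL_r(\Z),|\det|^e)$ by $p^e(1+\dots+p^{r-1})$, and on even period polynomials as
the classical Hecke operator.

Let $\Lambda_1\subset\Lambda$ be a direct summand of rank $r$. The operator $T_p$ also acts on the
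homology of the stabilizer of $\Lambda_1$, compatibly with the map to $H_*(\Gamma,M)$. A lattice
containing $\Lambda$ with index $p$ enlarges either $\Lambda_1$ or $\Lambda/\Lambda_1$, and each
enlargement of the quotient arises $p^r$ times. So on the terms of the Hochschild--Serre spectral
sequence we have the usual formula
\[T_p=T_p^{\Lambda_1}+p^r\,T_p^{\Lambda/\Lambda_1}.\]

Take $\Lambda_1=\Z x$. The class $[G]$ comes from $H_0$ of the Levi subgroup with coefficients in the
line $H_3(N,M)$, whose character is $|\cdot|^{m+3}\otimes|\det|^{-1}$. Its eigenvalue is therefore
\[p^{m+3}+1+p+p^2 .\]

Take $\Lambda_1=\Lambda_0$. Only the row $i=2$ of \eqref{kostant} contributes to the third homology of
the stabilizer, and $\gamma_f$ comes from its first constituent. If $a_p(f)$ is the Hecke eigenvalue
of $f$, then that of $\gamma_f$ is
\[p(1+p)+p^2\cdot p^{-2}a_p(f)=a_p(f)+p+p^2 .\]

These systems of eigenvalues are pairwise distinct, because those of the cuspidal eigenforms and of
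the Eisenstein series of weight $m+4$ are. The classes are non-zero by Lemmas~\ref{torus}
and~\ref{cusp}, so they are independent. Their number is the dimension given by
Theorem~\ref{input}~i).
\end{proof}

We can now conclude. Since $h_3=0$, the sequence \eqref{les} identifies $H^7(C(4))$ with the cokernel
of $\Delta:H_4(\Gamma_x,M'/M)\to H_3(\Gamma,M)$. By Lemmas~\ref{cusp} and~\ref{basis} this cokernel is
spanned by $[G]$, which proves ii).

Let $m>0$. The image of $\Delta$ contains the $s_{m+4}$ independent classes $\gamma_f$, while its
source has dimension at most $s_{m+4}$ by \eqref{bounds}. So $\Delta$ is injective, and its image is
exactly the span of the $\gamma_f$, which does not contain $[G]$. As $H_4(\Gamma,M)=0$, the sequence
\eqref{les} gives $H^6(C(4))=0$. As $H_5(\Gamma,M)=0$, it also gives
$\dim H^5(C(4))\le h_5\le s_{m+2}+s_{m+4}$. This proves iii).\qed

\end{document}
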